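\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\bup}{b^{\uparrow}}
\newcommand{\bdown}{b^{\downarrow}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\defect}{def}

\title{Combinatorial $n$-folds with a Linear Exponent\\ and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A combinatorial $n$-fold integer linear program (ILP) has $r$ global constraints with coefficients of absolute value at most $\Delta$, and $n$ blocks of non-negative variables, each with a prescribed sum. The known algorithms have a parameter dependency of either $(nr\Delta)^{O(r)}$ or $(r\Delta)^{O(r^2)}$. We give a deterministic algorithm that finds an optimal solution with $(r\Delta)^{O(r)}+h^{O(1)}$ arithmetic operations, where $h$ is the number of variables. Up to the constant in the exponent, this parameter dependency is the best one known even for a single block. The algorithm maintains a list of approximations of the optimum, which it alternately refines and prunes. The pruning rests on a lemma about zero-sum walks in complete graphs whose edges are labelled by small integer vectors.

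As a consequence, (i) ILPs with $m$ constraints and upper bounds on the variables can be solved in time $(m\Delta)^{O(m)}$ plus a polynomial, which refutes the ILP Hypothesis of Rohwedder and W\k{e}grzycki. We also obtain the parameter dependency $k^{O(k)}$ for (ii) closest string with $k$ strings and (iii) imbalance on graphs with a vertex cover of size $k$. For both problems, the exponent was previously at least quadratic in $k$.
\end{abstract}

\section{Introduction}\label{sec:intro}
An integer linear program (ILP) in standard form asks for
\[
\max\{c^Tx \mid Ax=b,\ x\in\ZZ_{\ge0}^h\}.
\]
The problem is NP-hard, but it becomes tractable when there are few constraints with small coefficients. If $A$ has $r$ rows and entries of absolute value at most $\Delta$, a parameter dependency of $(r\Delta)^{O(r)}$ suffices~\cite{EW20,JR23}. Many applications need further constraints of a very simple kind, such as an upper bound on each variable. For these, the best known bounds that are explicit in $r$ and $\Delta$, and polynomial in the input size, have $r^2$ in the exponent. We show that this loss can be avoided.

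\paragraph*{Combinatorial $n$-fold ILP}
Let $A=(A_1\ \cdots\ A_n)$ with $A_i\in\ZZ^{r\times t_i}$ and $r,t_i\ge1$. Let $h:=\sum_i t_i$, and let $\Delta\ge2$ be an integer that bounds the absolute values of the entries of $A$. Given $\bup\in\ZZ^r$, $\bdown\in\ZZ^n$ and $c\in\ZZ^h$, we consider
\begin{equation}\label{eq:nfold}
\max\Big\{c^Tx \;\Big|\; \sum_{i=1}^n A_ix^{(i)}=\bup,\quad \mathbf 1^Tx^{(i)}=\bdown_i \text{ and } x^{(i)}\in\ZZ_{\ge0}^{t_i}\text{ for all } i\in[n]\Big\},
\tag{$\spadesuit$}
\end{equation}
where $x=(x^{(1)},\dots,x^{(n)})$. Jansen, Kahler, Pirotton and Tutas~\cite{JKPT24} solve \eqref{eq:nfold} in time $(nr\Delta)^{O(r)}\log\|b\|_\infty$, where $b=(\bup,\bdown)$. The general $n$-fold algorithm of Cslovjecsek et al.~\cite{CEHRW21} is almost linear in $n$ and has parameter dependency $(r\Delta)^{O(r^2)}$. When the number of blocks is exponential in $r$, as it is for closest string, both exponents are at least quadratic in $r$.

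\paragraph*{Our contribution}
We remove the number of blocks from the base while keeping the exponent linear. Running times count arithmetic operations, and all hidden constants are absolute.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that finds an optimal solution of \eqref{eq:nfold}, or reports that there is none, in time $(r\Delta)^{O(r)}+h^{O(1)}$.
\end{theorem}

Once repeated columns are removed from each block, we have $h\le n(2\Delta+1)^r$. The theorem therefore replaces the factor $n^{O(r)}$ of~\cite{JKPT24} by $n^{O(1)}$. It also removes the dependence on $b$. In the bit model, the running time is $(r\Delta)^{O(r)}|I|^{O(1)}$, where $|I|$ is the input length.

Blocks with two columns already express upper bounds on variables.

\begin{corollary}\label{cor:bounded}
Let $A\in\{-\Delta,\dots,\Delta\}^{m\times n}$, $b\in\ZZ^m$ and $c,l,u\in\ZZ^n$. Then
$\max\{c^Tx\mid Ax=b,\ l\le x\le u,\ x\in\ZZ^n\}$
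can be solved in time $(m\Delta)^{O(m)}+n^{O(1)}$.
\end{corollary}

The \emph{ILP Hypothesis} of Rohwedder and W\k{e}grzycki~\cite{RW25} asserts that, for $\Delta=O(1)$ and every $\varepsilon>0$, the feasibility of such programs cannot be decided in time $2^{O(m^{2-\varepsilon})}\mathrm{poly}(n)$. Corollary~\ref{cor:bounded} gives $2^{O(m\log m)}+\mathrm{poly}(n)$, so the hypothesis is false.

We also improve two applications from~\cite{JKPT24}. The problems are defined in Section~\ref{sec:applications}.

\begin{corollary}\label{cor:string}
\textsc{Closest String} with $k$ strings of length $L$ can be solved in time $k^{O(k)}+O(k^2L)$.
\end{corollary}

\begin{corollary}\label{cor:imbalance}
\textsc{Imbalance} on graphs with $n$ vertices and a vertex cover of size $k$ can be solved in time $k^{O(k)}+n^{O(1)}$.
\end{corollary}

The previous worst-case parameter dependencies were $k^{O(k^2)}$~\cite{KKM20} and $2^{O(k^2)}$~\cite{JKPT24}, respectively. In~\cite{JKPT24}, the bound $k^{O(k)}$ is obtained under the assumption that only $k^{O(1)}$ types of columns or vertices occur.

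\subsection{Related Work}
Combinatorial $n$-folds were introduced by Knop, Kouteck\'y and Mnich~\cite{KKM20}, whose model also allows variable bounds inside the blocks and separable convex objectives. Their algorithm has parameter dependency $(r\Delta)^{O(r^2)}$. Besides~\cite{JKPT24}, the dependency $(nr\Delta)^{O(r)}$ for \eqref{eq:nfold} was obtained by Rohwedder~\cite{Roh25} and by Gupta, Jain, Seetharaman and Zehavi~\cite{GJSZ25}. Jansen, Ohnesorge and Schumacher~\cite{JOS26} recently extended it to non-linear functions of $Ax$.

For ILPs with $m$ rows and bounded variables, Eisenbrand and Weismantel~\cite{EW20} proved the bound $(m\Delta)^{O(m^2)}\mathrm{poly}(n)$. Rohwedder and W\k{e}grzycki~\cite{RW25} gave an algorithm with dependency $n^{m+1}O(m\Delta)^m$. They also showed that a subquadratic exponent for this problem is equivalent to one for binary closest string, discrepancy minimization, set multi-cover and set multi-packing.

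The closest recent work is by Chen, Mao and Zhang. After treating feasibility~\cite{CMZ26a}, they solved the bounded optimization problem, for every \emph{fixed} $m$ and $\varepsilon>0$, with one linear program and $O_m(n)+O_{m,\varepsilon}(\Delta^{2m+\varepsilon}\log^2(\|c\|_\infty+2))$ further operations~\cite{CMZ26b}. They then lowered the exponent slightly below $2m$~\cite{CMZ26c}. These bounds leave the dependence on $m$ unspecified, so they do not decide the ILP Hypothesis. On the other hand, for fixed $m$ their exponent of $\Delta$ is much smaller than ours. Their proofs use generalized arithmetic progressions and convex geometry, and our argument is independent of them.

Regarding lower bounds, 3-SAT is a special case of \eqref{eq:nfold} with constant $\Delta$, one row and one slack block per clause, and one block per variable. So a running time of $2^{O(r^{1-\varepsilon})}|I|^{O(1)}$ would solve 3-SAT with $s$ clauses in time $2^{O(s^{1-\varepsilon})}$. Knop, Pilipczuk and Wrochna~\cite{KPW20} exclude $2^{o(r\log r)}|I|^{O(1)}$ for standard-form ILPs with $0/1$ matrices, which need only one block. Their bound assumes the Exponential Time Hypothesis, of which a refutation has recently been claimed (see~\cite{DRW26}). None of our results depends on a hypothesis.

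\section{Overview}
We first treat \emph{unit instances}, where one column has to be chosen from each of $N$ blocks. In Section~\ref{sec:kernel}, a proximity argument in the style of~\cite{EW20} reduces the general case to a unit instance with $N\le(r\Delta)^{O(r)}$.

Like the algorithms in~\cite{JR23,JKPT24}, ours proceeds scale by scale and keeps few candidates at each scale. Our candidates are choices of columns, one of which differs from the optimum $x^*$ in at most $D$ blocks. A \emph{refinement} step decreases $D$ and multiplies the number of candidates by $(r\Delta)^{O(r)}$. There may be $\Theta(r)$ scales, so refinement alone would give a quadratic exponent again. The main new ingredient is a \emph{pruning} step, which brings the list back to size $(r\Delta)^{O(r)}$ at every scale. It has three parts.
\begin{enumerate}
\item We partition the blocks into $2D$ samples. On all but a few samples, $x^*$ remains optimal even if every block is replicated many times (Lemma~\ref{lem:stable}).
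\item On each sample, the difference of any two candidates can be slightly reweighted so that its image under $A$ is a small vector (Lemma~\ref{lem:weights}). The weights depend on the pair. Hence these vectors need not sum to zero along cycles, and a direct pigeonhole argument fails.
\item Nevertheless, every long list contains a small set of candidates that are connected by zero-sum walks \emph{inside that set} (Lemma~\ref{lem:walks}). From these walks we improve one of the candidates in the replicated sample, and we can discard it.
\end{enumerate}
Section~\ref{sec:applications} introduces the applications. Statements marked with $(\star)$ are proved in full in the appendix.

\subsection{Preliminaries}\label{sec:prelim}
We write $[k]:=\{1,\dots,k\}$ and $a^+:=\max(a,0)$, and $\log$ has base $2$. Until Section~\ref{sec:kernel}, we consider an instance of \eqref{eq:nfold} with $N\ge1$ blocks and $\bdown=\mathbf 1$ in which no block has repeated columns.

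A \emph{selection on} $R\subseteq[N]$ is a vector in $\{0,1\}^h$ that has exactly one $1$ in each block of $R$ and is zero elsewhere. If $R$ is not mentioned, then $R=[N]$. For $x\in\ZZ^h$, the vector $x_R$ agrees with $x$ on the blocks of $R$ and is zero elsewhere. Let $\dist_R(x,y)$ be the number of blocks of $R$ on which $x$ and $y$ differ, and let $\dist:=\dist_{[N]}$. Two selections on the same set satisfy $\|A(x-y)\|_\infty\le2\Delta\dist(x,y)$.

For $g,g'\in\ZZ^h$, we write $g\succ g'$ if $(c^Tg,g)$ is lexicographically larger than $(c^Tg',g')$. This is a total order that is compatible with addition. If the instance is feasible, $x^*$ denotes its $\succ$-largest solution, which is optimal. Statements about $x^*$ presuppose feasibility. Bounds on list sizes and running times do not.

\paragraph*{The Parameter $P$}
Let $P_0$ be a sufficiently large absolute integer constant, and set
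\[
P:=\max\{P_0,\ r,\ \Delta,\ \lceil\log N\rceil\},\qquad C:=P^{13},\qquad T:=P^{20},\qquad W:=P^{35}.
\]
We call a quantity \emph{moderate} if it is at most $N^aP^{ar}$ for an absolute constant $a$ that does not depend on $P_0$. Its logarithm is then at most $aP+aP\log P$. Only finitely many such constants occur, so we can choose $P_0$ such that all our moderate quantities are at most $2^{P^2}$. We also use $P\ge P_0$ without comment in estimates such as $72P^{12}\le P^{13}$. We have not optimized the exponents.

\paragraph*{Local Tables}
Let $y$ be a selection, $R\subseteq[N]$ and $m\in\ZZ_{\ge0}$. Group the selections $u$ on $R$ with $\dist(u,y_R)\le m$ by the value of $Au$. The \emph{table} $\calH(R,y,m)$ consists of $y_R$ and the $\succ$-largest member of each group.

\begin{lemma}\label{lem:table}
For $m\le P^{67}$, the table $\calH(R,y,m)$ has moderate size and can be computed in moderate time. If $\dist_R(x^*,y)\le m$, then it contains $x^*_R$.
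\end{lemma}
\begin{proof}
There are at most $(4m\Delta+1)^r$ groups. We process the blocks of $R$ one by one. For each number $j\le m$ of changes and each value of $A(u-y)$ on the processed blocks, we store the $\succ$-largest partial selection $u$. This is correct because $\succ$ is compatible with addition. It takes moderate time because each block has at most $(2\Delta+1)^r$ columns. Finally, if a selection $u\succ x_R^*$ on $R$ had $Au=Ax^*_R$, then $x^*-x^*_R+u\succ x^*$ would be a solution.
\end{proof}

\paragraph*{Balanced Partitions}
For a function $f$ and a set $R$, let $f(R):=\sum_{i\in R}f(i)$. The next lemma is a standard application of the method of conditional expectations~\cite{Rag88}.

\begin{lemma}[$\star$]\label{lem:partition}
Let $J$ be a finite set, let $f_1,\dots,f_s\colon J\to[-1,1]\cap\mathbb Q$, and let $s,q\ge1$. In time polynomial in $q$ and the input length, we can partition $J$ into $q$ possibly empty parts such that every part $R$ and every $j\in[s]$ satisfy
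\[
\Big|f_j(R)-\frac{f_j(J)}{q}\Big|\le\frac1q\sum_{i\in J}f_j(i)^2+\ln(4sq).
\]
\end{lemma}

\section{Combinatorial \texorpdfstring{$n$}{n}-fold Algorithm}\label{sec:algorithm}
We begin with three structural lemmas. From them we derive the pruning step, which we then combine with refinement.

\subsection{Structure of Candidate Solutions}
A selection $u$ on $R$ is \emph{unstable} if there are selections $u^1,\dots,u^T$ on $R$ with
\[
A(u^1+\dots+u^T)=T\cdot Au\qquad\text{and}\qquad u^1+\dots+u^T\succ T\cdot u.
\]
Otherwise it is \emph{stable}. Restrictions of $x^*$ can be unstable, but only few disjoint ones can. To show this, we use the sunflower lemma~\cite{ER60}: among more than $K!\,(T-1)^K$ distinct sets of size $K$, there are $T$ whose pairwise intersections all coincide. Its use for finding disjoint sets with equal sums goes back to Erd\H{o}s and S\'ark\"ozy~\cite{ES92}.

\begin{lemma}\label{lem:stable}
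In any partition of $[N]$, there are fewer than $P^{67}$ parts $R$ for which $x^*_R$ is unstable.
\end{lemma}
\begin{proof}
Let $K:=P^{23}$ and $U:=2K^2T\le P^{67}$. Suppose that $x^*$ is unstable on the parts $R_1,\dots,R_U$. Let $u^{t,j}$, for $j\in\ZZ/T\ZZ$, be the witnesses on $R_t$, and put $z_{t,j}:=A(u^{t,j}-x^*_{R_t})$. Then $\sum_jz_{t,j}=0$ for every $t$.

For $J\subseteq[U]$, define $Z(J):=(\sum_{t\in J}z_{t,j})_{j}\in\ZZ^{rT}$. The parts are disjoint, so $\|Z(J)\|_\infty\le2N\Delta$. Hence $Z$ takes at most $(4N\Delta+1)^{rT}\le2^{2P^2T}\le2^K$ values. As $\binom UK\ge(U/K)^K=(2KT)^K$, at least $(KT)^K>K!\,(T-1)^K$ sets of size $K$ have the same value. We apply the sunflower lemma to them and remove the common intersection. This leaves non-empty, pairwise disjoint sets $J_a$, for $a\in\ZZ/T\ZZ$, that all have the same value $Z(J_a)$.

For $s\in\ZZ/T\ZZ$, consider the selection
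\[
x^s:=x^*+\sum_a\sum_{t\in J_a}\big(u^{t,a+s}-x^*_{R_t}\big).
\]
It is a solution, since
\[
A(x^s-x^*)=\sum_a\sum_{t\in J_a}z_{t,a+s}=\sum_a\sum_{t\in J_0}z_{t,a+s}=\sum_{t\in J_0}\sum_jz_{t,j}=0.
\]
Moreover, $\sum_s(x^s-x^*)=\sum_a\sum_{t\in J_a}(\sum_ju^{t,j}-Tx^*_{R_t})\succ0$. So $x^s\succ x^*$ for some $s$, a contradiction.
\end{proof}

Next, let $x$ and $y$ be two candidates with $\|A(y-x)\|_\infty=O(q\Delta)$. If $R$ is a random sample of rate $1/q$, then $A(y-x)_R$ has a small mean. Its fluctuations, however, can be of order $\sqrt{\dist(x,y)/q}$, which may be exponential in $r$. They can be cancelled by changing the weight of each sampled block by a relative amount of at most $1/C$.

\begin{lemma}[$\star$]\label{lem:weights}
Let $1\le q\le2N$. Let $\calL$ be a non-empty set of at most $2^{P^2}$ selections with $\|A(y-x)\|_\infty\le2\Delta q$ for all $x,y\in\calL$. There is a partition of $[N]$ into $q$ parts such that the following holds for every part $R$ and all $x,y\in\calL$.
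\begin{enumerate}
\item[(i)] If $x_R=y_R$, then $\dist(x,y)\le8P^2q$.
\item[(ii)] There is $\eta\in\{-1,0,1\}^R$ such that the vector $e:=\sum_{i\in R}\eta_i(y-x)_{\{i\}}$ satisfies
\[
\big\|A\big(C(y-x)_R+e\big)\big\|_\infty\le W.
\]
\end{enumerate}
The partition and all vectors $e$ can be computed in time $|\calL|^{O(1)}$ times a moderate factor.
\end{lemma}
\begin{proof}[Proof Idea]
By Lemma~\ref{lem:partition}, every part can be made to reproduce the first and second moments of the vectors $A(y-x)_{\{i\}}$. A regularized least-squares fit then writes the fluctuation as a combination of the sampled vectors with tiny coefficients, plus a small remainder. We scale the coefficients by $C$ and round them.
\end{proof}

The third lemma is purely combinatorial. Consider a complete graph in which each ordered pair of distinct vertices has a \emph{label} $w(x,y)=-w(y,x)\in\ZZ^r$. The label of a walk is the sum of the labels of its steps. A walk is \emph{null} if its label is zero. In particular, a walk of length zero is null. The proof below uses ball growing in the manner of metric Ramsey theory~\cite{BLMN05}, followed by the subset-sum counting familiar from support bounds~\cite{ES06}.

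\begin{lemma}\label{lem:walks}
Let the complete graph on $V$ have labels with $\|w(x,y)\|_\infty\le W$, and let $P^{76r}<|V|\le2^{P^2}$. Then there are a set $S\subseteq V$ with $2\le|S|\le6P^6$ and a vertex $o\in S$ with the following property: every $y\in S$ is reached from $o$ by a null walk of length at most $6P^6$ that stays in $S$. The set and the walks can be computed in time $|V|^{O(1)}$ times a moderate factor.
\end{lemma}
\begin{proof}
A \emph{core} is a set $F\subseteq V$ with $|F|\ge2$, together with a vertex $o\in F$, such that every vertex of $F$ is reached from $o$ by a null walk in $F$ of length at most $5P^4$. We first find a core, and then a small subset of it.

\medskip\noindent\textbf{Step 1: Finding a core.}
Call a rooted tree on $s$ vertices of $V$ \emph{separating} if its depth is at most $\log s$ and no path in it between two distinct vertices is null. In such a tree, the paths from the root have pairwise distinct labels. Hence $s\le(2P^2W+1)^r\le P^{38r}<\sqrt{|V|}$. We describe a recursive procedure that receives a non-empty set $F\subseteq V$ and returns either a core or a separating tree on at least $\sqrt{|F|}$ vertices of $F$. On input $V$, it must then return a core.

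Let $m:=|F|$. If $m=1$, return the tree with one vertex. Otherwise, fix $o\in F$ and let $\tau:=2P^2+1$. For $j=0,\dots,2P^2$, let $B_j$ be the set of vertices that are reached from $o$ by a null walk in $F$ of length at most $j\tau$. If $B_{2P^2}=F$, we have found a core, because $2P^2\tau\le5P^4$.

Otherwise, the numbers $a_j:=|B_j|$ are non-decreasing and lie between $1$ and $m-1$. We claim that some $j<2P^2$ satisfies
\begin{equation}\label{eq:cut}
\sqrt{a_j}+\sqrt{m-a_{j+1}}\ge\sqrt m .
\end{equation}
If \eqref{eq:cut} fails for $j$, squaring gives
\[
a_{j+1}-a_j>2\sqrt{a_j(m-a_{j+1})}\ge2\min(a_j,\,m-a_{j+1}).
\]
Thus $a_{j+1}>3a_j$ or $m-a_j>3(m-a_{j+1})$. In both cases, the ratio $a_j/(m-a_j)$ at least triples from $j$ to $j+1$. This ratio lies between $1/m$ and $m$. A failure for all $j$ would therefore give $9^{P^2}\le m^2\le4^{P^2}$. This proves the claim.

For such a $j$, we recurse on the disjoint non-empty sets $B_j$ and $F\setminus B_{j+1}$. If one of the calls returns a core, we return it. Otherwise, we obtain separating trees with $s_1\le s_2$ vertices, and we make the root of the smaller tree a child of the other root. The new tree has depth at most $\max(1+\log s_1,\log s_2)\le\log(s_1+s_2)$. By \eqref{eq:cut}, it has at least $\sqrt m$ vertices. A path in it from $x\in B_j$ to $y\in F\setminus B_{j+1}$ lies in $F$ and has length at most $\tau$. If this path were null, then $y$ would belong to $B_{j+1}$. So the new tree is separating.

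There are fewer than $2|V|$ calls in total. In each call, a breadth-first search finds the sets $B_j$ and their walks. Its states are pairs of a vertex and a partial label of norm at most $5P^4W$.

\medskip\noindent\textbf{Step 2: Shrinking the core.}
Let $(F,o)$ be a core. Choose an inclusion-maximal set $X\subseteq F\setminus\{o\}$ such that the $2^{|X|}$ subset sums of $(w(o,x))_{x\in X}$ are distinct. We have $|X|<P^2$, because $P^2$ labels have at most $(2P^2W+1)^r<2^{P^2}$ subset sums. It follows that $2^{|X|}\le(2P^2W+1)^r$, so $3^{|X|}$ is moderate. By maximality, every $y\in F\setminus\{o\}$ has a representation
\begin{equation}\label{eq:signed}
w(o,y)=\sum_{x\in X}\varepsilon_x\,w(o,x)\qquad\text{with }\varepsilon_x\in\{-1,0,1\}.
\end{equation}
We find $X$ greedily, and these representations, by enumerating all signed sums.

For $x\in X$, let $Z_x$ be the closed walk that steps from $o$ to $x$ and returns along the reverse of the null walk from $o$ to $x$. Its label is $w(o,x)$ and its length is at most $5P^4+1$. Let $S$ consist of $o$, one other vertex of $F$, and all vertices of the walks $Z_x$. Then $2\le|S|\le6P^6$.

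To reach $y\in S\setminus\{o\}$, take the representation \eqref{eq:signed}. Traverse $Z_x$ backwards if $\varepsilon_x=1$ and forwards if $\varepsilon_x=-1$, and finally step from $o$ to $y$. This walk is null, stays in $S$, and has length at most $P^2(5P^4+1)+1\le6P^6$.
\end{proof}

\subsection{Pruning the List of Candidates}
In the next lemma, the bound on the size of the output does not depend on the size of the input list. This is what keeps the exponent linear.

\begin{lemma}\label{lem:prune}
There is a procedure $\textsc{Prune}(\calL,D)$ that receives a set $\calL$ of at most $2^{P^2}$ selections and an integer $D$ with $P^{67}\le D\le N$, and returns a set $\calL'\subseteq\calL$ with $|\calL'|\le2N\cdot P^{76r}$. If $\calL$ has a member within distance $D$ of $x^*$, then $\calL'$ has a member within distance $P^3D$ of $x^*$. The running time is $(|\calL|+1)^{O(1)}$ times a moderate factor.
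\end{lemma}
\begin{proof}
First, delete all $x\in\calL$ with $\|Ax-\bup\|_\infty>2\Delta D$. This keeps every member within distance $D$ of $x^*$. If nothing remains, return the empty set. Otherwise, apply Lemma~\ref{lem:weights} with $q:=2D$. We treat every part $R$ separately, each time starting from the whole remaining list.

Let $V_R\subseteq\calL$ contain one representative for each restriction $x_R$ that occurs in $\calL$. For each unordered pair in $V_R$, fix an orientation $(x,y)$, take the vector $e_{xy}:=e$ from Lemma~\ref{lem:weights}(ii), and set $e_{yx}:=-e_{xy}$. For all ordered pairs, define
\[
\Phi(x,y):=C(y-x)_R+e_{xy},\qquad w(x,y):=A\,\Phi(x,y).
\]
These labels are antisymmetric and have norm at most $W$. We show that, as long as $|V_R|>P^{76r}$, we can find some $x\in V_R$ for which $x_R$ is unstable. We then delete $x$ from $V_R$ and repeat.

Take $S$ and $o$ from Lemma~\ref{lem:walks}. For $y\in S$, let $\Phi_y$ be the sum of $\Phi$ along the null walk from $o$ to $y$. The first summands telescope, so
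\[
\Phi_y=C(y-o)_R+e_y,\qquad A\Phi_y=0,\qquad\|e_y\|_\infty\le6P^6 .
\]
The entries of $e_y$ sum to zero in each block. Since the walk stays in $S$, the vector $e_y$ is supported on columns that lie in blocks of $R$ and are used by some member of $S$. The vectors $\Phi_y$ are pairwise distinct, because the restrictions $y_R$ are distinct and $C>12P^6$.

Choose $x\in S$ such that $\Phi_x$ is $\succ$-smallest, and put
\[
g:=\sum_{y\in S}(\Phi_y-\Phi_x)=C\sum_{y\in S}(y-x)_R+e',\qquad\text{where }\|e'\|_\infty\le72P^{12}\le C.
\]
Then $Ag=0$, and $g\succ0$ because $|S|\ge2$. Consider the entry $g_j$ of a column $j$ in a block of $R$.
\begin{itemize}
\item If no member of $S$ uses $j$, then $g_j=0$.
\item If some member of $S$ uses $j$ but $x$ does not, then $g_j\ge C-C=0$.
\item If $x$ uses $j$, then $g_j\ge-C(|S|-1)-C\ge-6P^{19}\ge-T$.
\end{itemize}
So $Tx_R+g$ is a non-negative integer vector. It has sum $T$ in each block of $R$ and is zero elsewhere. Hence it is a sum of $T$ selections on $R$, and these show that $x_R$ is unstable.

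We return the union $\calL'$ of the final sets $V_R$. Its size is at most $q\cdot P^{76r}\le2N\cdot P^{76r}$.

Now let $y\in\calL$ satisfy $\dist(y,x^*)\le D$. At most $D$ of the $2D$ parts contain a block on which $y$ and $x^*$ differ. By Lemma~\ref{lem:stable}, $x^*$ is unstable on fewer than $P^{67}\le D$ parts. So there is a part $R$ on which $y_R=x^*_R$ is stable. The representative $y'$ of this restriction is never deleted from $V_R$. By Lemma~\ref{lem:weights}(i), we get $\dist(y',x^*)\le16P^2D+D\le P^3D$.
\end{proof}

\subsection{Solving Unit Instances}
Pruning loses a factor of $P^3$ in accuracy. The following lemma gains a factor of $P^4$.

\begin{lemma}[$\star$]\label{lem:refine}
There is a procedure $\textsc{Refine}(y,\ell)$ that receives a selection $y$ and an integer $\ell$ with $P^{16}\le\ell\le P^3N$, and returns a moderate number of selections in moderate time. If $\dist(y,x^*)\le\ell$, then one of them is within distance $\ell/P^4$ of $x^*$.
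\end{lemma}
\begin{proof}[Proof Idea]
We hash the blocks into groups that typically contain only $P^{O(1)}$ errors of $y$. On such a group, $x^*$ appears in a local table. We repeatedly halve the groups and merge the halves in pairs, as in the deterministic construction of $\varepsilon$-approximations~\cite{CM96}. Each halving only has to balance the differences between table entries. Chan~\cite{Chan26} similarly balances only canonical subsets for subset sum. In the end one group is left, and we try all entries of its table. A dynamic program extends each of them down the merge tree as consistently as possible.
\end{proof}

\begin{algorithm}[ht]
\caption{solveUnitInstance}\label{alg:main}
\begin{algorithmic}[1]
\State $D\gets N$; \ $\calL\gets\{y\}$ for an arbitrary selection $y$
\While{$D\ge P^{67}$}
  \State $\calL'\gets\textsc{Prune}(\calL,D)$
  \State $\calL\gets\bigcup_{y\in\calL'}\textsc{Refine}(y,P^3D)$
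  \State $D\gets\lfloor D/P\rfloor$
\EndWhile
\State $\mathcal X\gets\{x\in\bigcup_{y\in\calL}\calH([N],y,P^{67})\mid Ax=\bup\}$
\State \Return the $\succ$-largest member of $\mathcal X$, or ``infeasible'' if $\mathcal X=\emptyset$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:unit}
Algorithm~\ref{alg:main} solves unit instances in time $N^{O(1)}P^{O(r)}$.
\end{lemma}
\begin{proof}
After every iteration, $\calL$ is a union of at most $2N\cdot P^{76r}$ outputs of \textsc{Refine}. So $|\calL|$ has a moderate bound that is the same in all iterations. In particular $|\calL|\le2^{P^2}$, as \textsc{Prune} requires. There are at most $\log N$ iterations. Each of them takes moderate time, and so do the last two lines.

Suppose that the instance is feasible. Whenever the loop condition is tested, $\calL$ has a member within distance $D$ of $x^*$. Indeed, this is trivial for $D=N$, and Lemmas~\ref{lem:prune} and~\ref{lem:refine} turn a distance of at most $D$ into an integer distance of at most $P^3D/P^4$. At the end we have $D<P^{67}$, so $x^*\in\mathcal X$ by Lemma~\ref{lem:table}. If the instance is infeasible, then $\mathcal X$ is empty.
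\end{proof}

\subsection{Allowing Arbitrary Right-Hand Sides}\label{sec:kernel}
It remains to handle large block sums and to bound the number of blocks. The proof adapts the proximity argument of Eisenbrand and Weismantel~\cite{EW20}. A similar reduction for bounded ILPs is used in~\cite{CMZ26b}.

\begin{lemma}[$\star$]\label{lem:kernel}
In time $(r\Delta)^{O(r)}+h^{O(1)}$, we can either solve \eqref{eq:nfold} or reduce it to a unit instance with the same $r$ and $\Delta$, without repeated columns in a block, and with
\[
1\le N\le(12r\Delta+1)^r(4\Delta+1)^r.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:kernel}. Then $\log N=O(r\log(r\Delta))$, and so $P=(r\Delta)^{O(1)}$. By Lemma~\ref{lem:unit}, the unit instance can be solved in time $N^{O(1)}P^{O(r)}=(r\Delta)^{O(r)}$.
\end{proof}

\section{Applying the Algorithm}\label{sec:applications}
We now describe the applications. The formulations that prove Corollaries~\ref{cor:bounded}--\ref{cor:imbalance} are given in Appendix~\ref{app:applications}.

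\paragraph*{ILPs with Bounded Variables}
Rohwedder and W\k{e}grzycki~\cite{RW25} also state a \emph{Strong ILP Hypothesis}. For all $\delta\ge0$ and $\varepsilon>0$, it excludes the running time $2^{O(m^{2+\delta-\varepsilon})}\mathrm{poly}(n)$ when $\Delta=2^{m^\delta}$. Corollary~\ref{cor:bounded} gives $2^{O(m^{1+\delta}+m\log m)}+\mathrm{poly}(n)$, so this statement fails for every $\delta$. The same paper writes set multi-cover and set multi-packing on $m$ elements, and discrepancy minimization on $m$ sets, as bounded ILPs with $O(m)$ rows and constant $\Delta$. These problems can therefore be solved in time $m^{O(m)}\mathrm{poly}(n)$.

\paragraph*{Closest String Problem}
The input consists of strings $s_1,\dots,s_k$ of length $L$ over an arbitrary alphabet and an integer $d\ge0$. We look for a string of length $L$ that differs from every $s_j$ in at most $d$ positions.

\paragraph*{Imbalance Problem}
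Consider a linear ordering of the vertices of a simple graph. The imbalance of a vertex is the absolute difference between the number of its neighbors to the right and the number of its neighbors to the left. We look for an ordering that minimizes the sum of all imbalances.

\section{Conclusion}
Combinatorial $n$-fold ILPs of the form \eqref{eq:nfold} can be solved deterministically in time $(r\Delta)^{O(r)}+h^{O(1)}$. Up to the constant in the exponent, prescribed block sums or upper bounds on the variables thus leave the parameter dependency of standard-form ILPs unchanged.

Our constant is large, and it would be interesting to bring it close to the value $2$ that is known for standard-form ILPs~\cite{JR23}. Our proof also relies on splitting each block into independent unit blocks. It therefore covers neither variable bounds inside wider blocks, as in~\cite{KKM20}, nor general $n$-fold ILPs. We leave open whether these problems admit an exponent that is linear in $r$.

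\appendix

\section{Algorithm -- Omitted Details}

\subsection{Balanced Partitions}
\begin{proof}[Proof of Lemma~\ref{lem:partition}]
We may assume $J\neq\emptyset$. Put each element into a uniformly random part, independently of the others. Let $R$ be one of the parts and let $f$ be one of $\pm f_1,\dots,\pm f_s$. Since $e^t\le1+t+t^2$ for $|t|\le1$, we have
\[
\EE\,e^{f(R)}=\prod_{i\in J}\Big(1+\frac{e^{f(i)}-1}{q}\Big)\le\exp\Big(\frac{f(J)}q+\frac1q\sum_{i\in J}f(i)^2\Big).
\]
Hence the potential
\[
\Psi:=\sum_R\sum_f\exp\Big(f(R)-\frac{f(J)}q-\frac1q\sum_{i\in J}f(i)^2\Big)
\]
has expectation at most $2sq$. We fix the parts of the elements one after the other. Each conditional expectation of $\Psi$ is a sum of $2sq$ explicit products of positive factors. So it can be approximated in polynomial time with relative error $\epsilon:=1/(10|J|)$. We always choose the part with the smallest approximate value. In the end,
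\[
\Psi\le\Big(\frac{1+\epsilon}{1-\epsilon}\Big)^{|J|}\cdot2sq\le4sq.
\]
Every summand of $\Psi$ is then at most $4sq$, which is the claim.
\end{proof}

\subsection{Reweighting a Sample}
\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Let $\lambda:=P^{36}$, and let $\mathrm{Id}$ be the $r\times r$ identity matrix. We define $1+r+r^2$ functions on $[N]$ for each pair $(x,y)\in\calL^2$, and omit the pair from the notation.

\medskip\noindent\textbf{The functions.}
Let $v_i:=A(y-x)_{\{i\}}$, so that $\|v_i\|_2\le2\Delta\sqrt r\le P^2$. The matrix
\[
Q:=\lambda\,\mathrm{Id}+\frac1q\sum_{i\in[N]}v_iv_i^T
\]
is positive definite. By symmetric Gaussian elimination and scaling with powers of two, we compute an invertible rational matrix $B$ such that $BQB^T$ is diagonal with entries in $[\frac14,1]$. Put $a_i:=Bv_i$, with coordinates $a_{ij}$. Then
\[
BQB^T=\lambda BB^T+\frac1q\sum_ia_ia_i^T,
\]
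and both summands are positive semidefinite. It follows that
\[
\|B\|_2\le P^{-18},\qquad\|a_i\|_2\le P^{-16},\qquad\frac1q\sum_ia_{ij}^2\le1\quad\text{for all }j\in[r],
\]
where $\|B\|_2$ is the spectral norm. Therefore each of the functions
\[
i\mapsto a_{ij}\qquad\text{and}\qquad i\mapsto P^{16}a_{ij}a_{ij'}\qquad(j,j'\in[r])
\]
has values in $[-1,1]$ and satisfies $\frac1q\sum_if(i)^2\le1$. We add the function $f_0$ that is $\frac12$ on the blocks where $x$ and $y$ differ and $0$ elsewhere.

We apply Lemma~\ref{lem:partition} to the functions of all pairs at once. Their number is $s\le3r^2\cdot4^{P^2}$, and $q\le2N\le2^{P+1}$. Hence $1+\ln(4sq)\le2P^2$. Now fix a part $R$ and a pair $(x,y)$.

\medskip\noindent\textbf{Property (i).}
If $x_R=y_R$, then $f_0(R)=0$. With $d:=\dist(x,y)$, Lemma~\ref{lem:partition} gives $\frac d{2q}\le\frac d{4q}+2P^2$. So $d\le8P^2q$.

\medskip\noindent\textbf{Property (ii).}
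Define
\[
\xi:=\sum_{i\in R}v_i-\frac1qA(y-x),\qquad Q_R:=\lambda\,\mathrm{Id}+\sum_{i\in R}v_iv_i^T,\qquad\theta:=Q_R^{-1}\xi .
\]
The functions $i\mapsto a_{ij}$ show that every coordinate of $B\xi$ has absolute value at most $2P^2$. The functions $i\mapsto P^{16}a_{ij}a_{ij'}$ show that every entry of $B(Q_R-Q)B^T$ has absolute value at most $2P^{-14}$. The spectral norm of this matrix is thus at most $2rP^{-14}\le\frac18$. So all eigenvalues of $G:=BQ_RB^T$ are at least $\frac18$. From $\theta=B^TG^{-1}B\xi$, we obtain
\[
\|\theta\|_2\le P^{-18}\cdot8\cdot2P^2\sqrt r\le P^{-15}.
\]
Consequently, $\bar\eta_i:=-C\,v_i^T\theta$ satisfies $|\bar\eta_i|\le P^{13}P^2P^{-15}=1$. Since $\xi=Q_R\theta=\lambda\theta+\sum_{i\in R}(v_i^T\theta)v_i$, we have
\[
\sum_{i\in R}(C+\bar\eta_i)v_i=C\Big(\frac1qA(y-x)+\lambda\theta\Big).
\]
The maximum norm of the right-hand side is at most $P^{13}(2\Delta+P^{21})$.

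Finally, compute a vertex of the non-empty polytope
\[
\Big\{\eta\in[-1,1]^R\;\Big|\;\sum_{i\in R}\eta_iv_i=\sum_{i\in R}\bar\eta_iv_i\Big\}.
\]
All but at most $r$ of its coordinates are $\pm1$. We set the others to zero, which changes $\sum_i\eta_iv_i$ by at most $2r\Delta$ in the maximum norm. The resulting $\eta\in\{-1,0,1\}^R$ satisfies
\[
\Big\|\sum_{i\in R}(C+\eta_i)v_i\Big\|_\infty\le P^{13}(2\Delta+P^{21})+2r\Delta\le W .
\]
All steps take time polynomial in $|\calL|$, $h$ and $P$, and $h\le N(2\Delta+1)^r$ is moderate.
\end{proof}

\subsection{Refining a Candidate}
\begin{proof}[Proof of Lemma~\ref{lem:refine}]
Set
\[
m:=P^{16},\qquad m':=3(P+1)m,\qquad\delta:=2P^{10}.
\]
Let $q=2^k$ be the power of two with $\ell/m\le q<2\ell/m$. Then $1\le q\le N$, and hence $0\le k\le P$. Consider the complete binary tree with leaf set $\{0,1\}^k$. A node $v$ has height $j(v)$, which is $0$ for the leaves and $k$ for the root. Its parent is $p(v)$.

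We identify $[N]$ with a subset of the field with $2^{\lceil\log N\rceil}$ elements. The maps that send $i$ to the first $k$ bits of $\alpha i+\beta$ form a pairwise independent family of at most $4N^2$ functions $\varphi\colon[N]\to\{0,1\}^k$. We run the following procedure for every $\varphi$ in this family and every $\sigma=(\sigma_0,\dots,\sigma_{k-1})\in\{0,1\}^k$.

\medskip\noindent\textbf{The procedure.}
We construct sets $M_v\subseteq[N]$ and tables $\calH_v:=\calH(M_v,y,m')$ from the leaves upwards. For a leaf, let $M_v:=\varphi^{-1}(v)$. For each node $v$ other than the root, we split $M_v$ into two parts $M_v^0$ and $M_v^1$ such that
\begin{equation}\label{eq:halve}
\Big|\dist_{M_v^s}(u,u')-\tfrac12\dist(u,u')\Big|\le\delta\qquad\text{for all }u,u'\in\calH_v\text{ and }s\in\{0,1\}.
\end{equation}
To do so, we apply Lemma~\ref{lem:partition} with two parts and one function for each pair $(u,u')$. This function is $P^{-8}$ on the at most $2m'$ blocks where $u$ and $u'$ differ, and $0$ elsewhere. Since $\ln(8|\calH_v|^2)\le P^2$, the left-hand side of \eqref{eq:halve} is at most $P^8(m'P^{-16}+P^2)\le\delta$. The split is computed from $M_v$ and $y$ without reference to $\sigma$. We keep the half $K_v:=M_v^{\sigma_{j(v)}}$. For an inner node $v$ with children $v_1$ and $v_2$, we let $M_v:=K_{v_1}\cup K_{v_2}$. This is a disjoint union.

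An \emph{assignment} $u$ chooses an entry $u^v\in\calH_v$ for every node $v$. Its \emph{defect} is
\[
\defect(u):=\sum_{v\ne\mathrm{root}}2^{j(v)+1}\dist_{K_v}\big(u^v,u^{p(v)}\big).
\]
Each summand depends only on the two ends of one tree edge. So dynamic programming over the tree finds, for every choice at the root, an assignment of minimum defect. For each of these assignments, we output the selection $\sum_{v\text{ leaf}}u^v$. There are at most $4N^3$ pairs $(\varphi,\sigma)$. By Lemma~\ref{lem:table}, the number of outputs and the running time are moderate.

\medskip\noindent\textbf{A good choice of $\varphi$ and $\sigma$.}
Assume $\dist(y,x^*)\le\ell$. Let $\mu_v:=\dist_{M_v}(y,x^*)$ and $\mu_v^s:=\dist_{M_v^s}(y,x^*)$. Call $v$ \emph{light} if $\mu_v\le m'$, and \emph{heavy} otherwise. If $v$ is light, then $\calH_v$ contains both $y_{M_v}$ and $x^*_{M_v}$. For $0\le j\le k$, define
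\[
\vartheta_j:=2m+2j\delta\le3m,\qquad X_j:=2^j\sum_{v\,:\,j(v)=j}(\mu_v-\vartheta_j)^+ .
\]
A heavy node $v$ of height $j$ has $\vartheta_j\le\mu_v/(P+1)$, and therefore
\begin{equation}\label{eq:heavy}
\mu_v\le(1+1/P)(\mu_v-\vartheta_j).
\end{equation}

Let $\varphi$ be uniformly random and let $v$ be a leaf. Then $\mu_v$ has mean $\bar\mu\le\ell/q\le m$. By pairwise independence, its variance is at most $m$. Since $(t-m)^+\le t^2/(4m)$ for all real $t$, we get
\[
\EE(\mu_v-2m)^+\le\EE(\mu_v-\bar\mu-m)^+\le\tfrac14.
\]
So we can fix $\varphi$ with $X_0\le q/4$.

Now suppose that $\sigma_0,\dots,\sigma_{j-1}$ have been fixed, where $j<k$. They determine the sets $M_v$ of height $j$ and their splits. Because $(a+b)^+\le a^++b^+$, the average of $X_{j+1}$ over the two values of $\sigma_j$ is at most
\[
2^j\sum_{v\,:\,j(v)=j}\ \sum_{s\in\{0,1\}}\big(\mu_v^s-\tfrac12\vartheta_j-\delta\big)^+ .
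\]
If $v$ is light, \eqref{eq:halve} gives $\mu_v^s\le\mu_v/2+\delta$, so the inner sum is at most $(\mu_v-\vartheta_j)^+$. If $v$ is heavy, the inner sum is at most $\mu_v$, and we use \eqref{eq:heavy}. Hence we can fix $\sigma_j$ with $X_{j+1}\le(1+1/P)X_j$.

As $k\le P$, these choices give $X_j\le3q/4$ for all $j$. In particular, $(\mu_{\mathrm{root}}-\vartheta_k)^+<1$, so the root is light. By \eqref{eq:heavy}, we also have
\begin{equation}\label{eq:mass}
2^j\sum_{v\text{ heavy},\ j(v)=j}\mu_v\le2q\qquad\text{for all }j.
\end{equation}

\medskip\noindent\textbf{The quality of the output.}
Define an assignment $g$ by $g^v:=x^*_{M_v}$ for light nodes and $g^v:=y_{M_v}$ for heavy nodes. We bound each summand of $\defect(g)$ by the triangle inequality through $x^*$. Light nodes contribute nothing. A heavy node $v$ of height $j$ contributes at most $2^{j+1}\mu_v$ on the edge to its parent, and at most $2^j\mu_v$ in total on the edges to its children. Heavy nodes have heights below $k$, so \eqref{eq:mass} yields $\defect(g)\le6kq$.

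Let $u$ be the assignment that the procedure finds for the choice $g^{\mathrm{root}}$ at the root. Then $\defect(u)\le6kq$ as well. Put
\[
Y_j:=2^j\sum_{v\,:\,j(v)=j}\dist(u^v,g^v),
\]
so that $Y_k=0$. For every node $v$ other than the root, \eqref{eq:halve} and the triangle inequality give
\[
\dist(u^v,g^v)\le2\Big(\dist_{K_v}(u^v,u^{p(v)})+\dist_{K_v}(u^{p(v)},g^{p(v)})+\dist_{K_v}(g^{p(v)},g^v)\Big)+2\delta .
\]
We multiply by $2^j$ and sum over the $q/2^j$ nodes of height $j$. The middle terms add up to $Y_{j+1}$. Summing over $j=0,\dots,k-1$ then gives
\[
Y_0\le\defect(u)+\defect(g)+2kq\delta\le12kq+2kq\delta .
\]
By \eqref{eq:mass} for $j=0$, the selection $\sum_{v\text{ leaf}}g^v$ is within distance $2q$ of $x^*$. So the distance of the output $\sum_{v\text{ leaf}}u^v$ from $x^*$ is at most
\[
Y_0+2q\le16P\delta q\le16P\cdot2P^{10}\cdot\frac{2\ell}{P^{16}}=\frac{64\,\ell}{P^5}\le\frac{\ell}{P^4}.\qedhere
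\]
\end{proof}

\subsection{Reduction to Unit Instances}
We use the Steinitz lemma in the form of Grinberg and Sevast'yanov~\cite{GS80}. For any norm on $\RR^r$, vectors of norm at most $\beta$ with sum zero can be ordered such that all partial sums have norm at most $r\beta$. We also use that a linear program can be solved with a number of arithmetic operations that is polynomial in the encoding length of its constraint matrix~\cite{Tar86}.

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
If some $\bdown_i$ is negative, the instance is infeasible. We delete the blocks with $\bdown_i=0$. Among equal columns of a block, we keep one of largest profit.

\medskip\noindent\textbf{Rounding the relaxation.}
The feasible region of the linear relaxation is a polytope. If it is empty, we report infeasibility. Otherwise, we compute an optimal vertex $\bar x$. This takes $(hr\log\Delta)^{O(1)}\le h^{O(1)}+(r\Delta)^{O(1)}$ operations. The vertex has at most $n+r$ positive entries, and every block contains at least one of them. So the blocks with two or more positive entries contain at most $2r$ of them in total, and all other blocks are integral.

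We round each entry up or down such that all block sums are preserved. This gives $z\in\ZZ^h_{\ge0}$ with $\|Az-\bup\|_\infty\le2r\Delta$ whose support is contained in that of $\bar x$. Let $a_j$ denote the $j$-th column of $A$. By complementary slackness, there is $\pi\in\RR^r$ such that every column $j$ in the support of $z$ maximizes $c_j-\pi^Ta_j$ within its block.

\medskip\noindent\textbf{Proximity.}
We regard block $i$ as $\bdown_i$ copies of a unit block, to which $z$ assigns initial columns. This gives an equivalent unit instance, which we do not write down. Assume that it is feasible. Take an optimal solution that changes the initial column in as few copies as possible, say in $\ell$ copies. Let $v_1,\dots,v_\ell$ be the differences between the new and the initial columns. They are non-zero and have maximum norm at most $2\Delta$, and their sum is $t:=\bup-Az$.

No non-empty subfamily of the $v_i$ has sum zero. Otherwise, undoing these changes would preserve feasibility and would change the profit by
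\[
\sum(c_{\mathrm{initial}}-c_{\mathrm{new}})\ge\sum\pi^T(a_{\mathrm{initial}}-a_{\mathrm{new}})=0,
\]
contradicting the choice of $\ell$.

If $\ell\ge1$, apply the Steinitz lemma to the vectors $v_i-t/\ell$, which have maximum norm at most $4\Delta$. In the resulting order, every partial sum of the $v_i$ has maximum norm at most $4r\Delta+\|t\|_\infty\le6r\Delta$. The $\ell+1$ partial sums are distinct integer vectors. Hence $\ell<\Gamma:=(12r\Delta+1)^r$.

\medskip\noindent\textbf{Marking.}
For each non-zero $v\in\{-2\Delta,\dots,2\Delta\}^r$, consider the copies in which the initial column can be changed by exactly $v$. We mark $\Gamma$ of them for which this change has the largest gain in profit, or all of them if there are fewer.

Suppose that the above solution changes an unmarked copy by $v$. Then $\Gamma>\ell$ copies were marked for $v$, so one of them is unchanged. Moving the change to that copy preserves feasibility and the number of changes, and it does not decrease the profit. Repeating this, we obtain an optimal solution that changes only marked copies.

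We may therefore fix all unmarked copies to their initial columns and subtract their contribution from $\bup$. If no copy is marked, it only remains to test whether $z$ is a solution. Otherwise, the marked copies form the required unit instance, with $N\le\Gamma(4\Delta+1)^r$.

Copies of the same block with the same initial column are interchangeable. So the marking can be carried out on the at most $h^2$ pairs of an initial and a new column, with multiplicities given by $z$, by sorting them by difference and gain. Together with writing down the unit instance and translating its solution back, this takes time $h^{O(1)}+(r\Delta)^{O(r)}$.
\end{proof}

\section{Applications -- Omitted Details}\label{app:applications}
In this appendix, $\mathbf e_j$ denotes the $j$-th unit vector.

\subsection{ILPs with Bounded Variables}
\begin{proof}[Proof of Corollary~\ref{cor:bounded}]
After a shift of the variables, we may assume $l=0$. For each variable $j$, we create a block with sum $u_j$ and two columns: the $j$-th column of $A$ with profit $c_j$, and the zero vector with profit $0$. This is an equivalent instance of \eqref{eq:nfold} with $r=m$ and $h=2n$, and Theorem~\ref{thm:main} applies.
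\end{proof}

\subsection{Closest String Problem}
\begin{proof}[Proof of Corollary~\ref{cor:string}]
We use the formulation by column types of Gramm, Niedermeier and Rossmanith~\cite{GNR03}, as do~\cite{KKM20,JKPT24}. The \emph{type} of a position is the partition of $[k]$ into the classes of strings that have the same letter there. There are at most $k^k$ types, and we count their occurrences in time $k^{O(k)}+O(k^2L)$. At each position, it suffices to consider letters that occur in some input string at that position.

For each occurring type, we create a block whose sum is the number of its positions. For every class $Y$ of the type, the block has a column equal to the indicator vector of $[k]\setminus Y$. Row $j$ then counts the mismatches with $s_j$. For each $j\in[k]$, we add a slack block with columns $\mathbf e_j$ and $0$ and with sum $d$. With $\bup:=d\cdot\mathbf 1$, the instance is feasible if and only if the desired string exists. It has $r=k$, $\Delta=2$ and $h\le k^{k+1}+2k$. Theorem~\ref{thm:main} solves it in time $k^{O(k)}$, and one more pass over the positions produces the string.
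\end{proof}

\subsection{Imbalance Problem}
\begin{proof}[Proof of Corollary~\ref{cor:imbalance}]
We follow the approach of Fellows et al.~\cite{FLMRS08}. By branching on edges, we find a vertex cover of size $k$ in time $2^kn^{O(1)}\le4^k+n^{O(1)}$. We group the other vertices by their neighborhoods, which gives at most $2^k$ groups. We then try all $k!$ orderings $w_1,\dots,w_k$ of the cover. For a fixed ordering, all imbalances are determined by how many vertices of each group lie in each of the $k+1$ gaps.

For each group, we create a block whose sum is the size of the group and which has one column per gap. The $i$-th entry of this column is $0$ if the group is not adjacent to $w_i$. Otherwise, it is $1$ if the gap lies to the right of $w_i$, and $-1$ if it lies to the left. The cost of the column is the imbalance of a vertex of the group placed in this gap.

For each $i\in[k]$, we add a block with sum $n$ and columns $\mathbf e_i$, $-\mathbf e_i$ and $0$, whose costs are $1$, $1$ and $0$. Let $\bup_i$ be the number of left neighbors of $w_i$ in the cover minus the number of its right neighbors in the cover. Row $i$ then forces the contribution of the added block to equal the total number of left neighbors of $w_i$ minus its total number of right neighbors. The cheapest way to achieve this costs exactly the imbalance of $w_i$. So the minimum cost equals the smallest total imbalance for this ordering of the cover.

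We take the negated costs as profits. The instance has $r=k$, $\Delta=2$ and $h\le(k+1)2^k+3k$. By Theorem~\ref{thm:main}, all $k!$ instances can be solved in total time $k^{O(k)}$.
\end{proof}

\end{document}
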